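\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\UU}{\overline{\mathcal A}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ee}{\mathbf e}
\newcommand{\wB}{\widetilde B}
\newcommand{\Poi}{\{\cdot,\cdot\}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
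\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Cluster structures compatible with Belavin--Drinfeld brackets]
{Cluster structures compatible with Belavin--Drinfeld brackets on simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that the Poisson brackets on a simple Lie group given by Belavin--Drinfeld data are compatible with a regular complete cluster structure. We prove this for all aperiodic data on all simply connected simple complex Lie groups, and show that aperiodicity is necessary for a cluster structure with the predicted toric action and an irreducible exchange matrix. We also show that the extended conjecture, which allows generalized exchange relations, fails for $SL_8$.
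\end{abstract}

\maketitle

\section{Introduction}

Poisson brackets compatible with a cluster structure were defined in \cite{GSV03}. Gekhtman, Shapiro, Stolin and Vainshtein \cite{GSSV} showed that, for an irreducible exchange matrix of full rank, one such bracket and the global toric action produce all the others. For Grassmannians, they identified the resulting family with the simplest class in the Belavin--Drinfeld classification of R-matrices \cite{BD}. It was then conjectured in \cite[Conjecture 3.2]{GSV12} that every Belavin--Drinfeld class corresponds in the same way to a cluster structure on the group itself. The conjecture was later extended to the brackets $\Poi_{R,R'}$ defined by two R-matrices, with generalized exchange relations allowed; see \cite{Ple,GSV26}.

Let $\G$ be a connected, simply connected, simple complex Lie group with the set of simple roots $\Pi$, and let $\iota=-w_0$ be the opposition involution. A Belavin--Drinfeld class is labeled by a triple $\Gamma=(\Gamma_1,\Gamma_2,\gamma)$, where $\gamma\colon\Gamma_1\to\Gamma_2$ is a bijection between subsets of $\Pi$. It comes with a subtorus $\HH_\Gamma$ of the Cartan subgroup of dimension $k_\Gamma=|\Pi\setminus\Gamma_1|$. A pair $(\Gamma,\Gamma')$ is {\em aperiodic\/} if the partially defined map
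\begin{equation}\label{phi}
\phi=\iota\circ(\gamma')^{-1}\circ\iota\circ\gamma
\end{equation}
has no periodic orbits on $\Pi$.

The trivial triple was treated in \cite{GSV12} on the basis of \cite{BFZ}; see \cite{QY} for the description of $\C[\G]$ with stable variables not inverted. For $SL_n$, the conjecture was proved for the Cremmer--Gervais triple in \cite{CG}, for oriented aperiodic pairs in \cite{Ple}, and for all aperiodic pairs in \cite{Uni}. Eisner and Stella \cite{ES} recently constructed such cluster structures on $Sp_{2n}$. Generalized cluster structures for particular periodic data in type $A$ were found in \cite{Per,GSV26}. Our first result covers all types and all pairs.

\begin{theorem}\label{mainintro}
The pair $(\Gamma,\Gamma')$ is aperiodic if and only if $\G$ carries a cluster structure with the following properties:

{\rm (i)} it has $k_\Gamma+k_{\Gamma'}$ stable variables, and its exchange matrix has full rank and an irreducible principal part;

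{\rm (ii)} it is regular, and its upper cluster algebra is $\C[\G]$;

{\rm (iii)} its global toric action is the action of $\HH_\Gamma\times\HH_{\Gamma'}$ by left and right multiplication;

{\rm (iv)} it is compatible with $\Poi_{R,R'}$ for all $R$ in the class $\Gamma$ and $R'$ in the class $\Gamma'$;

{\rm (v)} every compatible bracket is the sum of a multiple of a fixed $\Poi_{R,R'}$ and the bracket defined by an element of $\bigwedge^2\Lie(\HH_\Gamma\times\HH_{\Gamma'})$.
\end{theorem}

This is the list of properties in \cite{GSV12}, with two changes. Following \cite{ES}, we state (v) for all compatible brackets. We have also added irreducibility to (i). In the proof of necessity, it serves only to make the compatibility nondegenerate.

The Poisson--Lie case is $R=R'$. If $w_0=-1$ and $\Gamma=\Gamma'$, then $\phi$ is the identity on $\Gamma_1$, so in these types only the trivial triple admits a structure as above. One might expect generalized exchange relations to repair all periodic cases. They do not.

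\begin{theorem}\label{counterintro}
There are Belavin--Drinfeld R-matrices $R,R'$ for $SL_8$ such that $\Poi_{R,R'}$ is not compatible with any regular complete cluster structure, generalized or not.
\end{theorem}

Thus the extended conjecture is false. We do not classify the periodic pairs for which a generalized structure exists.

Our method is to reverse the argument of \cite{GSSV}. There, the exchange matrix is given, and the toric action is used to find the brackets. Here, the bracket and the toric action are given, and we show that together they force a binomial exchange relation on every non-Poisson divisor in the complement of a log-canonical torus (Theorem~\ref{criterion}). As a result, regularity and completeness are proved without computing any cluster variable. This criterion is a kind of converse to the theorem of \cite{MNTY} on the open torus orbit of symplectic leaves in a cluster variety. Defining cluster variables by the boundary divisors of a torus follows \cite{GLSS}, and viewing a mutation as a blow-up follows \cite{GHK}. The torus that we use comes from the rational Poisson map of \cite{Uni}, which was proved there to be invertible for aperiodic pairs in type $A$. The obstruction behind Theorem~\ref{counterintro} compares a Picard group with a permutation module, a device that we borrow from rationality problems such as \cite{CKPR}.

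Section~\ref{tori} recalls cluster structures and proves the criterion. Section~\ref{rmat} deals with the brackets $\Poi_{R,R'}$ and the Poisson map. Theorem~\ref{mainintro} is proved in Section~\ref{groups}. Theorem~\ref{counterintro} is made precise and proved in Section~\ref{general} as Theorem~\ref{counter}.

\section{Cluster structures and log-canonical tori}\label{tori}

A {\em seed\/} consists of free generators $x_1,\dots,x_d$ of a field of rational functions over $\C$ and an integer $n\times d$ matrix $\wB=(b_{kj})$ whose left $n\times n$ block, the {\em principal part\/} $B$, is skew-symmetrizable. The first $n$ variables are {\em mutable}, and the other $m=d-n$ are {\em stable}. The matrix $B$ is {\em irreducible\/} if the graph with the edges $\{k,l\}$, $b_{kl}\ne0$, is connected. The mutation in direction $k\le n$ replaces $x_k$ by
\[
x_k'=x_k^{-1}\Big(\prod_{b_{kj}>0}x_j^{b_{kj}}+\prod_{b_{kj}<0}x_j^{-b_{kj}}\Big)
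\]
and changes $\wB$ by the usual rule \cite{BFZ}. A {\em cluster structure\/} is a mutation class of seeds. We put $y_k=\prod_jx_j^{b_{kj}}$. The {\em global toric action\/} is the action of the identity component of the group of rescalings of $x_1,\dots,x_d$ that fix all $y_k$. Its Lie algebra is $\ker\wB\subset\C^d$.

The {\em upper cluster algebra\/} $\UU$ consists of the functions that, in every seed, are Laurent polynomials with no stable variables in the denominator. A cluster structure in the function field of an affine variety $\M$ is {\em regular\/} if the variables of all seeds lie in $\C[\M]$, and {\em complete\/} if, in addition, $\UU=\C[\M]$.

A Poisson bracket is {\em log-canonical\/} in $x_1,\dots,x_d$ if $\{x_i,x_j\}=\Omega_{ij}x_ix_j$ for a complex matrix $\Omega$. It is {\em compatible\/} with a cluster structure if it is log-canonical in every seed. We use the following known facts.

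\begin{proposition}\label{known}
Let $\rank\wB=n$.

{\rm (i)} \cite[Corollary 1.7, Proposition 1.8]{BFZ} Let $L$ be the ring of Laurent polynomials in all variables of a seed, and let $L_1,\dots,L_n$ be such rings for the adjacent seeds. Then $L\cap L_1\cap\dots\cap L_n$ does not depend on the seed.

{\rm (ii)} \cite[Theorem 1.4]{GSV03} A bracket that is log-canonical in a given seed is compatible if and only if $\wB\Omega=[D\ \ 0]$ with $D$ diagonal. If $B$ is irreducible, all such $D$ are multiples of one invertible matrix.

{\rm (iii)} \cite[Proposition 2.2]{GSSV} The compatible brackets with a given $D$ are obtained from one of them by adding arbitrary elements of $\bigwedge^2\ker\wB$.
\end{proposition}

Part (iii) is stated in \cite{GSSV} for skew-symmetric irreducible $B$; in general, it is immediate from (ii).

For $j>n$, let $\nu_j$ be the valuation that assigns to a Laurent polynomial the lowest exponent of $x_j$. No exchange binomial is divisible by $x_j$, so $\nu_j$ does not depend on the seed. Hence, for $\rank\wB=n$,
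\begin{equation}\label{upper}
\UU=\{f\in L\cap L_1\cap\dots\cap L_n:\ \nu_j(f)\ge0\text{ for all }j>n\},
\end{equation}
and $\UU$ contains the variables of all seeds.

By a {\em log-canonical torus\/} in a Poisson variety we mean a Zariski open subset $\T\cong(\C^*)^d$ on which the bracket is log-canonical. Laurent monomials on $\T$ are called {\em characters}. If a torus acts on $\T$, then it acts by translations.

\begin{theorem}\label{criterion}
Let $\M$ be a smooth affine Poisson variety such that $\C[\M]$ is factorial and has only constant units. Let $\T\subset\M$ be a log-canonical torus with rational $\Omega$, and let $\vartheta$ be its invariant volume form. Assume that a torus $\cS$ acts on $\M$ and preserves $\T$, and that no nontrivial character of $\T$ is an $\cS$-invariant Casimir function.

Then suitably scaled equations $x_j$ of the components $D_j$ of $\M\setminus\T$ form a seed of a regular complete compatible cluster structure of full rank. Moreover:

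{\rm (i)} $\vartheta$ has no zeros and at most simple poles on $\M$, and the following are equivalent: $x_k$ is stable; $\vartheta$ has a pole along $D_k$; $D_k$ is a Poisson subvariety;

{\rm (ii)} if $x_k$ is mutable, then $y_k$ is $\cS$-invariant and generates the group of characters that restrict to nonzero constants on $D_k$.
\end{theorem}

\begin{proof}
Since $\T$ is affine, each $D_j$ is a divisor. Let $x_j$ be its irreducible equation. The units of $\C[\T]$ are exactly the scalar multiples of monomials in the $x_j$. So there are $d=\dim\M$ divisors, the $x_j$ are coordinates on $\T$, and $\vartheta=\bigwedge_jd\log x_j$. In particular, the poles of $\vartheta$ are simple.

The vector fields $H_j=\{\log x_j,\cdot\}$ and the fields generated by $\cS$ lie in $\Lie\T=\C^d$. Their span is defined over $\Q$ and is not annihilated by any nontrivial character. Hence it is all of $\C^d$. Let $\pi$ be the Poisson bivector and $2r=\rank\Omega$. It follows that
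\[
\vartheta^{-1}=\mathrm{const}\cdot\pi^r\wedge s_1\wedge\dots\wedge s_{d-2r}
\]
for some $s_i\in\Lie\cS$. The right hand side is regular on $\M$, so $\vartheta$ has no zeros.

Fix $k$. The functions $x_j$, $j\ne k$, define a rational map $D_k\dashrightarrow(\C^*)^{d-1}$. Let $Z$ be the closure of its image. The residue of $\vartheta$ along $D_k$ is the pullback of the invariant volume form on $(\C^*)^{d-1}$. Thus $\vartheta$ has a pole along $D_k$ if and only if $Z=(\C^*)^{d-1}$.

Suppose that there is a pole, and declare $x_k$ stable. No nonzero Laurent polynomial in the other variables vanishes on $D_k$, so $\ord_{D_k}=\nu_k$. The field $H_k$ does not decrease $\nu_k$. Therefore $\{x_k,f\}$ vanishes on $D_k$ for every regular $f$, and $D_k$ is Poisson.

Suppose that there is no pole, and declare $x_k$ mutable. The fields $H_j$, $j\ne k$, and those generated by $\cS$ are regular at a general point of $D_k$ and tangent to $D_k$. They span a subspace of codimension at most one in $\C^d$. Its projection to $\C^{d-1}$ has codimension at most one and is tangent to $Z\ne(\C^*)^{d-1}$. So this projection is a rational hyperplane, and
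\[
Z=\{y_k=c_k\},\qquad c_k\in\C^*,
\]
where $y_k=\prod_{j\ne k}x_j^{b_{kj}}$ is a primitive character that annihilates the hyperplane. This gives (ii) and shows that $\{y_k,x_j\}=0$ for $j\ne k$. As $y_k$ is $\cS$-invariant, it is not a Casimir function, so the rational number $d_k=\{\log y_k,\log x_k\}$ is nonzero. Replacing $y_k$ by its inverse if needed, we make $d_k>0$.

Write $y_k-c_k=x_k^e\eta$ with $e\ge1$ and $\ord_{D_k}\eta=0$. Complete $y_k$ to a basis $y_k,z_1,\dots,z_{d-2}$ of the characters of $(\C^*)^{d-1}$. Then
\[
\vartheta=\pm y_k^{-1}x_k^{e-1}\,dx_k\wedge d\eta\wedge d\log z_1\wedge\dots\wedge d\log z_{d-2}.
\]
Since $\vartheta$ has no zeros, $e=1$. Consequently $\{\eta,x_k\}=d_ky_k$ does not vanish on $D_k$, and $D_k$ is not Poisson. This finishes the proof of (i).

The functions $\eta$ and $x_j$, $j\ne k$, define a birational map from $\M$ to a torus $\T_k$. This map is regular at a general point of $D_k$ and pulls the invariant volume form back to $\pm\vartheta$. So it is \'etale at that point, and identifies the local ring of $D_k$ with the local ring of the divisor $\{y_k=c_k\}\subset\T_k$. A function in $\C[\T]$ can have no poles on $\T_k$ other than this divisor. Hence
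\begin{equation}\label{local}
\{f\in\C[\T]:\ \ord_{D_k}f\ge0\}=\C[\T]\cap\C[\T_k].
\end{equation}

List the mutable variables first. We have $\wB\Omega=[D\ \ 0]$ with $D=\diag(d_k)$. Thus $\wB$ has full rank. The matrix $\wB\Omega\wB^T=DB^T$ is skew-symmetric, so $B$ is skew-symmetrizable. The characters $y_k$ are independent, and we can rescale the $x_j$ so that all $c_k=-1$. Then $\eta$ differs from $x_k'$ by a monomial in the other variables, and $\C[\T_k]=L_k$. Finally, $\C[\M]$ consists of the elements of $\C[\T]$ that have no poles along the $D_j$. By \eqref{upper} and \eqref{local}, it equals $\UU$. Compatibility follows from Proposition~\ref{known}(ii).
\end{proof}

\section{R-matrices and Poisson maps}\label{rmat}

\subsection{}
Let $\g=\n_-\oplus\h\oplus\n_+$ be the Lie algebra of $\G$, with projections $\pi_-,\pi_0,\pi_+$ and Chevalley generators $e_{\pm\alpha}$, $\alpha\in\Pi$. Put $\ell=|\Pi|$ and $\bb_\pm=\h\oplus\n_\pm$. The corresponding subgroups are $\HH$, $\N_\pm$ and $\B_\pm$. We fix an invariant form $(\ ,\ )$ that is rational on the weights, use it to identify $\h^*$ with $\h$, and denote adjoint operators by an asterisk. The ring $\C[\G]$ is factorial and has only constant units.

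A {\em Belavin--Drinfeld triple\/} is an isometry $\gamma\colon\Gamma_1\to\Gamma_2$ between subsets of $\Pi$ that has no periodic orbits. It defines a nilpotent endomorphism $\gamma$ of the Lie algebra $\n_+$, which sends $e_\alpha$ to $e_{\gamma\alpha}$ for $\alpha\in\Gamma_1$ and to zero otherwise. The adjoint $\gamma^*$ is the endomorphism of $\n_-$ defined in the same way by $\gamma^{-1}$. We keep this notation for the induced endomorphisms of $\N_\pm$. The Lie algebra $\h_\Gamma$ of $\HH_\Gamma$ is the orthogonal complement of the linearly independent vectors $\alpha-\gamma\alpha$, $\alpha\in\Gamma_1$.

The R-matrices in the class $\Gamma$ are given by
\begin{equation}\label{R}
R_+=\frac1{1-\gamma}\pi_+-\frac{\gamma^*}{1-\gamma^*}\pi_-+R_0\pi_0,\qquad R_-=R_+-1=-R_+^*,
\end{equation}
where the operator $R_0$ on $\h$ satisfies
\begin{equation}\label{R0}
R_0+R_0^*=1,\qquad R_0(\alpha-\gamma\alpha)=\alpha\quad\text{for }\alpha\in\Gamma_1;
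\end{equation}
see \cite{BD,Ple}. The solutions of \eqref{R0} form an affine space over $\bigwedge^2\h_\Gamma$, which is defined over $\Q$. The Yang--Baxter equation says that
\[
\fl=\{(R_+\xi,R_-\xi):\ \xi\in\g\}
\]
is a subalgebra of $\g\oplus\g$. By \eqref{R} and \eqref{R0}, the components of any $(x,y)\in\fl$ satisfy
\begin{equation}\label{match}
\begin{gathered}
y_+=\gamma x_+,\qquad x_-=\gamma^*y_-,\qquad x_0=R_0(x_0-y_0),\\
(x_0,\alpha)=(y_0,\gamma\alpha)\quad\text{for }\alpha\in\Gamma_1.
\end{gathered}
\end{equation}

Define the gradients by $(\nabla f,\xi)=\frac d{dt}f(e^{t\xi}X)|_{t=0}$ and $(\nabla'f,\xi)=\frac d{dt}f(Xe^{t\xi})|_{t=0}$. Two R-matrices $R$ and $R'$ in the classes $\Gamma$ and $\Gamma'$ define the Poisson bracket
\begin{equation}\label{bracket}
\{f,g\}_{R,R'}=(R'_\pm\nabla'f,\nabla'g)-(R_\pm\nabla f,\nabla g),
\end{equation}
where either sign may be used in both terms. From now on, $\cS=\HH_\Gamma\times\HH_{\Gamma'}$. Changing $R$ and $R'$ within their classes adds an element of $\bigwedge^2\Lie\cS$ to the bracket.

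Put $R_+^{\st}=\pi_++R_0\pi_0$. This is an R-matrix in the trivial class with the same Cartan part as $R$, and $R^{\st}_\pm$ takes values in $\bb_\pm$. We denote by $\Poi_{\st}$ the bracket defined by $R^{\st}$ and $R'^{\,\st}$.

The transposition $X\mapsto X^T$, that is, the anti-automorphism that fixes $\HH$ and exchanges $e_\alpha$ with $e_{-\alpha}$, exchanges the left and the right. It takes $\Poi_{R,R'}$ to the bracket defined by $((\gamma')^{-1},R_0'^{\,*})$ on the left and $(\gamma^{-1},R_0^*)$ on the right.

\subsection{}
Let $\G^\circ=\B_+w_0\B_+\cap\B_-w_0\B_-$. Its complement in $\G$ consists of $2\ell$ irreducible divisors $E_\alpha^\pm=\overline{\B_\pm s_\alpha w_0\B_\pm}$. Their equations are generalized minors $\Delta_\alpha^\pm$ satisfying
\begin{equation}\label{weights}
\Delta_\alpha^\pm(bUb')=b^{\mp\omega_\alpha}\,(b')^{\pm\iota\omega_\alpha}\,\Delta_\alpha^\pm(U),\qquad b,b'\in\B_\pm,
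\end{equation}
where $\omega_\alpha$ are the fundamental weights. We need two more standard facts.

First, the Hamiltonian fields of $\Poi_{\st}$ and the fields generated by $\HH\times\HH$ span every tangent space of $\G^\circ$; see \cite{KZ}.

Second, each double reduced word for $(w_0,w_0)$ defines a seed that consists of generalized minors and has the stable variables $\Delta_\alpha^\pm$. This seed and each adjacent seed are coordinate systems on open tori in $\G^\circ$ \cite[Theorem 2.10, Lemma 2.12]{BFZ}. The torus $\T$ of this seed is log-canonical for $\Poi_{\st}$, with rational $\Omega$ if $R_0,R_0'$ are rational \cite[Section 4]{GSV12}. In both facts, the general case follows from the case $R_0=R_0'=1/2$, because the two brackets differ by an element of $\bigwedge^2(\h\oplus\h)$ and the minors are homogeneous.

We use a word of the form $(j_1,\dots,j_N,-j_N,\dots,-j_1)$. The principal part of its exchange matrix is irreducible. Indeed, by \cite[Definition 2.2]{BFZ}, the mutable vertices with a given letter form a horizontal path, and the last positive occurrences of two letters adjacent in the Dynkin diagram are joined by an inclined edge.

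For weights $\lambda=\sum a_\alpha\omega_\alpha$ and $\mu=\sum b_\alpha\omega_\alpha$, put $\Delta^{\lambda,\mu}=\prod(\Delta_\alpha^+)^{a_\alpha}(\Delta_\alpha^-)^{b_\alpha}$. Apply \eqref{bracket} with the lower sign to $\Delta_\alpha^+$ and with the upper sign to $\Delta_\alpha^-$. By \eqref{weights}, the Hamiltonian field of $\log\Delta^{\lambda,\mu}$ for $\Poi_{\st}$ is
\begin{equation}\label{ham}
\dot U=\big(R_0(\lambda-\mu)-\lambda\big)U+U\big(R_0'\iota(\lambda-\mu)-\iota\lambda\big).
\end{equation}

\begin{lemma}\label{casimir}
Every character of $\T$ that is a Casimir function of $\Poi_{\st}$ has the form $\Delta^{\lambda,\mu}$. The $\cS$-invariant Casimir characters form a lattice whose rank is the number of periodic orbits of $\phi$.
\end{lemma}

\begin{proof}
The divisor of a Casimir character is Poisson and $\HH\times\HH$-invariant, so it does not meet $\G^\circ$. This proves the first claim.

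By \eqref{weights}, $\Delta^{\lambda,\mu}$ is invariant under $\HH_\Gamma$ if and only if $\lambda-\mu=\nu-\gamma\nu$ for some $\nu$ in the span of $\Gamma_1$. Here $\gamma$ is extended linearly. In this case, by \eqref{R0}, the first term in \eqref{ham} vanishes if and only if $\lambda=\nu$. So the conditions on the left say that $\lambda$ lies in the span of $\Gamma_1$ and $\mu=\gamma\lambda$. Likewise, the conditions on the right say that $\iota\lambda$ lies in the span of $\Gamma_1'$ and $\iota\mu=\gamma'\iota\lambda$. Together they mean that $\mu=\gamma\lambda$ and that $\lambda$ is a $\phi$-invariant linear combination of simple roots in the domain of $\phi$. The sums over the periodic orbits form a basis of such combinations.
\end{proof}

For trivial triples, Lemma~\ref{casimir} allows us to apply Theorem~\ref{criterion} to $\T\subset\G$ and the torus $\HH\times\HH$. The divisors $E_\alpha^\pm$ are Poisson by \eqref{ham}. The components of $\G^\circ\setminus\T$ are not, by the first standard fact. Therefore
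\begin{equation}\label{theta}
\vartheta=\vol\Big/\prod_{\alpha\in\Pi}\Delta_\alpha^+\Delta_\alpha^-,
\end{equation}
where $\vol$ is a bi-invariant volume form on $\G$. We call the components $D_k$ of $\G^\circ\setminus\T$, and the corresponding characters $y_k$, {\em inner}.

\begin{lemma}\label{inner}
The inner characters generate a subgroup of finite index in the group of $\HH\times\HH$-invariant characters of $\T$. The matrix $(\ord_{D_l}y_k)$, with $k$ and $l$ inner, is irreducible.
\end{lemma}

\begin{proof}
There are $\dim\G-2\ell$ inner characters. They are independent and invariant, and $\HH\times\HH$ acts with finite kernel. This gives the first claim.

Each torus adjacent to $\T$ contains a divisor on which the mutated minor vanishes, the other minors of the seed do not, and the exchange binomial of \cite{BFZ} vanishes. By counting, these are all the inner divisors. By Theorem~\ref{criterion}(ii), the ratio of the two terms of this binomial is a nonzero power of $y_k$. So our matrix has the same zero entries as the principal part in \cite{BFZ}.
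\end{proof}

\subsection{}
For $U\in\G^\circ$, define $u\in\N_+$ and $v\in\N_-$ by $U\in uw_0\B_+$ and $U\in\B_-w_0v$. The equations
\[
\hat u=\gamma(\hat u)\,u,\qquad \hat v=v\,\gamma'^*(\hat v)
\]
have unique solutions in $\N_+$ and $\N_-$, namely the finite products $\hat u=\cdots\gamma^2(u)\gamma(u)u$ and $\hat v=v\,\gamma'^*(v)(\gamma'^*)^2(v)\cdots$. Put
\begin{equation}\label{h}
h\colon\G^\circ\to\G,\qquad h(U)=\gamma(\hat u)\,U\,\gamma'^*(\hat v).
\end{equation}
This definition commutes with the transposition. Up to conventions, the map $h$ and the next proposition are due to \cite{Uni}. We include a proof in our normalization.

\begin{proposition}\label{poisson}
For any pair $(\Gamma,\Gamma')$, the map $h$ is Poisson from $\Poi_{\st}$ to $\Poi_{R,R'}$.
\end{proposition}

\begin{proof}
Let $X=h(U)$ and $a=\gamma(\hat u)$, and write ${}^gA=\Ad_gA\Ad_g^{-1}$. Identify $T_X\G$ with $\g$ by the right translation, and $T_U\G$ with $T_X\G$ by $\delta U\mapsto a\,\delta U\,\gamma'^*(\hat v)$. The two bivectors become the skew-symmetric operators
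\[
P_0={}^{aU}R'^{\,\st}_\pm-\bar R_\pm,\qquad P={}^XR'_\pm-R_\pm,\qquad\text{where }\bar R_\pm={}^aR^{\st}_\pm.
\]
We have $dh=1+C+C'$, where $C$ and $C'$ come from the variation of the left and the right factor in \eqref{h}. Put $\nu=\delta\hat u\,\hat u^{-1}$. Then $\delta a\,a^{-1}=\gamma\nu$ and $\Ad_a(\delta u\,u^{-1})=(1-\gamma)\nu$. The latter vector is the projection of $\Ad_a(\delta U\,U^{-1})$ to $\n_+$ along $\Ad_{\hat u}\bb_-$. Hence
\[
C=\frac{\gamma}{1-\gamma}\,{}^{\hat u}\pi_+,\qquad C^*=-\,{}^{\hat u}\pi_-\,R_+.
\]

The operator $C$ annihilates $\Ad_{\hat u}\bb_-=\Ad_{aU}\bb_+$. So $CP_0=-C\bar R_+$ and, by taking adjoints, $P_0C^*=-\bar R_-C^*$. Since $v$ depends only on $\B_-U$, the operator $C'$ annihilates $\Ad_a\bb_-$. Thus $C'P_0C^*=0$, and
\[
dh\,P_0\,dh^*=P_0+(CP_0+P_0C^*+CP_0C^*)+(C'P_0+P_0C'^*+C'P_0C'^*).
\]
It suffices to show that the first sum in parentheses equals $\bar R_+-R_+$. By transposition, the second one then equals ${}^XR'_+-{}^{aU}R'^{\,\st}_+$. The required identity can be written as
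\begin{equation}\label{key}
(1+C)\bar R_+(1+C^*)-C^*=R_+.
\end{equation}

The subalgebra $\fl$ contains $(\nu,\gamma\nu)$ for all $\nu\in\n_+$, so it is stable under $\Ad_{(\hat u,a)}$. Given $\xi\in\g$, we can therefore write $R_+\xi=\Ad_{\hat u}x$ and $R_-\xi=\Ad_ay$ with $(x,y)\in\fl$. Then $C^*\xi=-\Ad_{\hat u}x_-$, and
\[
(1+C^*)\xi=\big[\Ad_{\hat u}(x_0+x_+)-\Ad_ay_+\big]-\Ad_a(y_0+y_-).
\]
The term in square brackets lies in $\Ad_a(x_0+\n_+)$. By \eqref{match}, it equals $\bar R_+(1+C^*)\xi$, and it also equals $\Ad_{\hat u}x_0+(1-\gamma)\Ad_{\hat u}x_+$. The operator $1+C$ fixes $\Ad_{\hat u}x_0$ and acts on $\n_+$ as $(1-\gamma)^{-1}$. So the left hand side of \eqref{key} sends $\xi$ to $\Ad_{\hat u}(x_0+x_++x_-)=R_+\xi$.
\end{proof}

\begin{proposition}\label{embed}
{\rm (i)} For any pair, $h$ is dominant and $\cS$-equivariant.

{\rm (ii)} For an aperiodic pair, $h$ is an open embedding and $h^*\vol=\vol$.
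\end{proposition}

\begin{proof}
(i) Equivariance holds because $\gamma$ commutes with the conjugation by $\HH_\Gamma$, and $\gamma'^*$ with the conjugation by $\HH_{\Gamma'}$.

For $\epsilon\in\C$, multiply the images of the Chevalley generators under $\gamma$ and $\gamma'^*$ by $\epsilon$. Then \eqref{h} defines maps $h_\epsilon$ that depend regularly on $\epsilon$, and $h_0$ is the inclusion. For $\epsilon\ne0$, there is $t\in\HH$ with $t^{\gamma\alpha-\alpha}=\epsilon$ for all $\alpha\in\Gamma_1$. With a similarly chosen $t'\in\HH$, we have
\begin{equation}\label{conj}
h_\epsilon(U)=t\,h(t^{-1}Ut'^{-1})\,t'.
\end{equation}
The Jacobian $h_\epsilon^*\vol/\vol$ equals $1$ at $\epsilon=0$. So $h_\epsilon$ is dominant for small $\epsilon$, and hence so is $h$.

(ii) For $g\in\N_\pm$, let $\supp g$ be the smallest subset of $\Pi$ whose standard Levi subgroup contains $g$. It describes the smallest parabolic subgroup that contains $g$ and $\B_\mp$, so it depends only on $\B_\mp g\B_\mp$.

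By construction,
\[
h(U)\in\hat u\,w_0\B_+\,\gamma'^*(\hat v)\ \cap\ \gamma(\hat u)\,\B_-w_0\,\hat v.
\]
Suppose that $h(U_1)=h(U_2)$, and put $p=\hat u_2^{-1}\hat u_1$ and $q=\hat v_2\hat v_1^{-1}$. Then
\[
w_0^{-1}pw_0\in\B_+\gamma'^*(q)\B_+,\qquad \gamma(p)\in\B_-w_0qw_0^{-1}\B_-.
\]
Therefore $\iota(\supp p)\subset(\gamma')^{-1}(\supp q)$ and $\iota(\supp q)\subset\gamma(\supp p)$, where each map is applied to the elements of its domain. Thus $\supp p\subset\phi(\supp p)$, which means that $\phi$ permutes $\supp p$. By aperiodicity, $p=1$. Then $q=1$ and $U_1=U_2$. An injective morphism between smooth complex varieties of the same dimension is an open embedding.

By \eqref{conj}, every $h_\epsilon$ is an open embedding. So, for fixed $U$, the Jacobian of $h_\epsilon$ is a polynomial in $\epsilon$ without roots. It is therefore equal to its value $1$ at $\epsilon=0$.
\end{proof}

\section{Simple Lie groups}\label{groups}

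\subsection{}
Assume that $(\Gamma,\Gamma')$ is aperiodic. We use $h$ to regard the characters of $\T$ and the form $\vartheta$ as rational objects on the target copy of $\G$. The units of $\C[\G^\circ]$ modulo constants form a lattice of rank $2\ell$. Since $\C[\G]$ is factorial and has only constant units, $\G\setminus h(\G^\circ)$ consists of exactly $2\ell$ irreducible divisors. We call them {\em outer}.

\begin{lemma}\label{outer}
{\rm (i)} For each $\alpha\in\Gamma_1$, there is an outer divisor along which $\Delta_\alpha^+$ has order $1$, $\Delta^-_{\gamma\alpha}$ has order $-1$, and all other $\Delta^\pm_\delta$, $\delta\in\Pi$, have order $0$.

{\rm (ii)} For each $\alpha\in\Gamma_1'$, the same holds with $\Delta^-_{\iota\gamma'\alpha}$ and $\Delta^+_{\iota\alpha}$ in place of $\Delta_\alpha^+$ and $\Delta^-_{\gamma\alpha}$.
\end{lemma}

\begin{proof}
Part (ii) follows from (i) by transposition. To prove (i), put $\beta=\gamma\alpha\ne\alpha$ and $\ee_\alpha(t)=\exp(te_\alpha)$. Let $\N^\alpha$ be the unipotent radical of $\B_+\cup\B_+s_\alpha\B_+$. Write
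\[
u=u_1\ee_\alpha(p),\qquad u_1=u_1(U)\in\N^\alpha,\quad p=p(U)\in\C.
\]
The map $(u_1,p)\mapsto u_1\ee_\alpha(p)w_0\B_+$ extends to an isomorphism from $\N^\alpha\times\mathbb P^1$ onto the union of the Schubert cells of $w_0$ and $s_\alpha w_0$, with $p=\infty$ on the smaller cell. So, at a general point of $E_\alpha^+$, the map $u_1$ is regular and $p$ has a simple pole.

Since $\ee_\beta(t)\in\N^\alpha$, the function $p$ is invariant under the left multiplication by $\ee_\beta(t)$. Hence the shear
\[
\tau(U)=\ee_\beta(-p(U))\,U
\]
is birational and preserves $\vol$. We claim that $h\circ\tau$ is regular at a general point of $E_\alpha^+$.

The element $u$ that corresponds to $\tau(U)$ is $\ee_\beta(-p)u_1\ee_\alpha(p)$. Let $\hat u_1$ solve $\hat u_1=\gamma(\hat u_1)u_1$. As $\gamma(\ee_\alpha(p))=\ee_\beta(p)$, the element $\hat u$ that corresponds to $\tau(U)$ is $\hat u_1\ee_\alpha(p)$. Thus
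\[
\gamma(\hat u)\,\tau(U)=\gamma(\hat u_1)\,U,
\]
which is regular. The remaining factor $\gamma'^*(\hat v)$ is a regular function of the coset $\B_-\tau(U)$, as long as this coset lies in $\B_-w_0\B_-$. The coset extends regularly to $p=\infty$, where it equals $\B_-s_\beta U$. For any $U$, the open sets $s_\beta U\B_+\B_-$ and $\B_-w_0\B_-$ meet, and $E_\alpha^+$ is invariant under the right multiplication by $\B_+$. So $s_\beta U\in\B_-w_0\B_-$ for general $U\in E_\alpha^+$, and the claim follows.

The map $h\circ\tau$ is birational and preserves $\vol$. Hence it is a local isomorphism at a general point of $E_\alpha^+$ and takes $E_\alpha^+$ to a divisor. The order of $\Delta_\delta^\pm$ along this divisor is the order of $\Delta_\delta^\pm\circ\tau$ along $E_\alpha^+$. The shear preserves all these minors except for $\Delta_\beta^-$, and
\[
\Delta_\beta^-(\tau(U))=\Delta_\beta^-(U)-p(U)\,\Delta_\beta^-(\dot s_\beta U)
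\]
for a suitable representative $\dot s_\beta$ of $s_\beta$. We have just seen that the last factor does not vanish identically on $E_\alpha^+$. This gives the stated orders. The divisor is outer because $\Delta_\alpha^+$ vanishes on it.
\end{proof}

\subsection{}
We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{mainintro}]
Let the pair be aperiodic, and choose rational $R_0$ and $R_0'$. By Propositions~\ref{poisson} and~\ref{embed}, $h(\T)$ is an $\cS$-invariant log-canonical torus for $\Poi_{R,R'}$. By Lemma~\ref{casimir}, it satisfies the assumptions of Theorem~\ref{criterion}. We obtain a cluster structure of full rank that is compatible with $\Poi_{R,R'}$ and has property (ii).

Since $h$ preserves $\vol$, formula \eqref{theta} holds on the target. So $\vartheta$ has no poles along the inner divisors, nor along the $|\Gamma_1|+|\Gamma_1'|$ distinct divisors of Lemma~\ref{outer}. The number of stable variables therefore satisfies
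\[
m\le2\ell-|\Gamma_1|-|\Gamma_1'|=k_\Gamma+k_{\Gamma'}=\dim\cS.
\]
On the other hand, $\cS$ acts with finite kernel and fixes all $y_k$. Thus $\Lie\cS$ embeds into $\ker\wB$, which has dimension $m$. We conclude that $m=k_\Gamma+k_{\Gamma'}$ and $\ker\wB=\Lie\cS$. This proves (iii), and shows that Lemma~\ref{outer} lists all mutable outer divisors.

Recall that $b_{kl}=\ord_{D_l}y_k$. By Theorem~\ref{criterion}(ii), the characters $y_k$ for inner $k$ are those of Lemma~\ref{inner}, up to inversion. So the inner vertices form a connected graph. Let $D_l$ be a mutable outer divisor. By Lemma~\ref{outer}, one of the products $\Delta_\delta^+\Delta_\delta^-$ has order $1$ along $D_l$, since neither $\gamma$ nor $\gamma'$ has a fixed point. By \eqref{weights}, this product is $\HH\times\HH$-invariant. Hence a power of it is a monomial in the inner characters, and $b_{kl}\ne0$ for some inner $k$. This completes the proof of (i). Properties (iv) and (v) now follow from Proposition~\ref{known}(ii),(iii) and the equality $\ker\wB=\Lie\cS$.

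Conversely, suppose that a cluster structure has properties (i), (iii) and (iv). Fix $R$ and $R'$, and write $\wB\Omega=[D\ \ 0]$. The matrix $D$ is either zero or invertible. The map $h$ is Poisson, $\cS$-equivariant and generically \'etale, so statements about general tangent spaces pull back to $\Poi_{\st}$.

If $D=0$, then all Hamiltonian fields are tangent to the $\cS$-orbits. By the first standard fact, $\HH\times\HH$ would have an open orbit in $\G^\circ$, which is impossible since $\dim\G>2\ell$. So $D$ is invertible, and the columns of $\Omega$ together with $\ker\wB=\Lie\cS$ span $\C^d$. In other words, the Hamiltonian fields and the fields generated by $\cS$ span a general tangent space. Then $\Poi_{\st}$ has no nonconstant $\cS$-invariant Casimir functions, and the pair is aperiodic by Lemma~\ref{casimir}.
\end{proof}

\section{Generalized cluster structures}\label{general}

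In a generalized cluster structure, the exchange binomials are replaced by polynomials with more terms \cite{Per,GSV26}. Their form plays no role below. If such a structure on $\G$ is regular and complete, then the variables of a seed lie in $\C[\G]$, and every element of $\C[\G]$ is a Laurent polynomial in them. Hence the set where none of these variables vanishes is an open torus, which is log-canonical for any compatible bracket. So Theorem~\ref{counterintro} is a consequence of the following statement.

\begin{theorem}\label{counter}
Let $\G=SL_8$, and let
\[
\gamma\colon(\alpha_5,\alpha_6,\alpha_7)\mapsto(\alpha_1,\alpha_2,\alpha_3),\qquad
\gamma'\colon(\alpha_1,\alpha_2,\alpha_3)\mapsto(\alpha_7,\alpha_6,\alpha_5).
\]
For $(R_0,R_0')$ outside a countable union of proper affine subspaces, $\Poi_{R,R'}$ has no log-canonical torus in $\G$. For arbitrary $(R_0,R_0')$, it has no $\cS$-invariant log-canonical torus.
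\end{theorem}

\begin{proof}
The second claim follows from the first one: an $\cS$-invariant torus remains log-canonical when an element of $\bigwedge^2\Lie\cS$ is added to the bracket.

We will use the following description of a log-canonical torus. It splits as $\T_0\times\T_1$, where the characters of $\T_0$ are the Casimir characters. The flows of the fields $\{\log x_j,\cdot\}$ generate a Zariski dense subgroup of $\T_1$. So the field of rational Casimir functions is $\C(\T_0)$, and every Poisson hypersurface is $\T_1$-invariant.

{\em Step 1: Casimir functions.}
Divide $8\times8$ matrices into $4\times4$ blocks. By \eqref{bracket}, a Hamiltonian field has the form
\[
\dot X=Xx'-xX=Xy'-yX,\qquad (x,y)\in\fl,\quad(x',y')\in\fl'.
\]
Let $J$ be the antidiagonal $4\times4$ matrix with alternating entries $\pm1$. By \eqref{match}, $x$ and $x'$ are block upper triangular, $y$ and $y'$ are block lower triangular, and, modulo scalar matrices,
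\[
y_{11}\equiv x_{22},\qquad y'_{22}\equiv-J(x'_{11})^TJ^{-1}.
\]
In particular, $\dot X_{21}=X_{21}x'_{11}-x_{22}X_{21}$ and $\dot X_{12}=X_{12}y'_{22}-y_{11}X_{12}$. For $M=X_{12}JX_{21}^T$, this gives $\dot M=zM+Mz^T$ with some matrix $z$. So the hypersurface $\det M=0$ is Poisson, and the spectrum of
\[
\Phi=M(M^T)^{-1}
\]
is preserved. The matrix $\Phi$ has determinant $1$ and is similar to its inverse. Its characteristic polynomial is therefore $t^4+c_1t^3+c_2t^2+c_1t+1$, and $c_1,c_2$ are Casimir functions.

{\em Step 2: a Picard group.}
Let $Z_0$ be any nonempty open set of pairs $(c_1,c_2)$ for which this polynomial has distinct roots. Let $Z\subset(\C^*)^2$ be the set of all $\zeta=(\zeta_1,\zeta_2)$ such that $\zeta_1^{\pm1},\zeta_2^{\pm1}$ are the roots for a point of $Z_0$. Put
\[
\widetilde\G=\big\{(X,\zeta)\in\G\times Z:\ \det M\ne0,\ \ \Phi\text{ has the eigenvalues }\zeta_1^{\pm1},\zeta_2^{\pm1}\big\}.
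\]
Writing the equation $M=\Phi M^T$ in an eigenbasis of $\Phi$, we find that
\[
M=g\,\diag\left(\begin{pmatrix}0&\zeta_1\\1&0\end{pmatrix},\begin{pmatrix}0&\zeta_2\\1&0\end{pmatrix}\right)g^T,
\]
where $g\in GL_4$ is unique up to the right multiplication by the torus $\mathcal K=\{\diag(t_1,t_1^{-1},t_2,t_2^{-1})\}$. Write $g=\diag(s,1,1,1)g_1$ with $g_1\in SL_4$. The matrix $X$ is determined by $M$, $X_{21}\in GL_4$, $A=X_{12}^{-1}X_{11}$ and $A'=X_{21}^{-1}X_{22}$, and $\det X=\det M\det(AA'-1)$. Hence
\begin{equation}\label{product}
\begin{gathered}
\widetilde\G\cong SL_4/\mathcal K\times GL_4\times Y,\\
Y=\{(s,\zeta,A,A'):\ \zeta\in Z,\ \ s^2\zeta_1\zeta_2\det(AA'-1)=1\}.
\end{gathered}
\end{equation}
Solving for $\zeta_2$ identifies $Y$ with an open subset of an affine space. So $\Pic\widetilde\G=\Pic(SL_4/\mathcal K)$ is the character lattice $\Z^2$ of $\mathcal K$. The eigenline bundles of $\Phi$ for $\zeta_1$ and $\zeta_2$ form a basis, and those for $\zeta_1^{-1}$ and $\zeta_2^{-1}$ are their inverses. Consequently, the automorphism
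\[
w(X,\zeta_1,\zeta_2)=(X,\zeta_2,\zeta_1^{-1})
\]
of order $4$ acts on $\Pic\widetilde\G\otimes\C$ with the eigenvalues $\pm\sqrt{-1}$.

{\em Step 3: there are no other Casimir functions.}
We have $\dim\h_\Gamma=\dim\h_{\Gamma'}=4\ge2$. So, by \eqref{ham}, a monomial $\Delta^{\lambda,\mu}$ that is not $\cS$-invariant is a Casimir function of $\Poi_{\st}$ only for $(R_0,R_0')$ in a proper affine subspace. Choose $(R_0,R_0')$ outside all these subspaces. The map $\phi$ has two periodic orbits, $\{\alpha_5,\alpha_7\}$ and $\{\alpha_6\}$. By Lemma~\ref{casimir}, the Casimir field of $\Poi_{\st}$ has transcendence degree $2$. As $h$ is dominant and Poisson, the Casimir field of $\Poi_{R,R'}$ has transcendence degree at most $2$.

By \eqref{product}, the map $(c_1,c_2)$ is dominant. Its general fiber is irreducible, because $\det(AA'-1)$ is not a square. Thus $\C(c_1,c_2)$ is algebraically closed in $\C(\G)$, and it is the whole Casimir field.

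{\em Step 4: the contradiction.}
Suppose that $\T_0\times\T_1\subset\G$ is a log-canonical torus. By Step 3, $(c_1,c_2)$ is a birational map from $\T_0$ to $\C^2$. Use it to identify a sufficiently small set $Z_0$ with an open subset of $\T_0$. The hypersurface $\det M=0$ is Poisson, so after shrinking $Z_0$ it does not meet $Z_0\times\T_1$. Then $Z\times\T_1$ is a $w$-invariant open subset of $\widetilde\G$, and $w$ acts only on its first factor.

Let $\mathcal D$ be the finite set of prime divisors of $\widetilde\G$ that lie outside $Z\times\T_1$. Since $\Pic(Z\times\T_1)=0$, there is a $w$-equivariant exact sequence
\[
\C[Z\times\T_1]^\times\longrightarrow\Z^{\mathcal D}\longrightarrow\Pic\widetilde\G\longrightarrow0.
\]
A unit on $Z\times\T_1$ is the product of a unit on $Z$ and a character of $\T_1$. The former is a unit on all of $\widetilde\G$, and the latter is fixed by $w$. So $w$ acts trivially on the image of the first map. By Step 2, its eigenvalues on $\C^{\mathcal D}$ are $\sqrt{-1},-\sqrt{-1},1,\dots,1$.

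But $w$ acts on $\C^{\mathcal D}$ by permuting the basis. Since $w^4=1$ and $\sqrt{-1}$ is an eigenvalue, this permutation has a cycle of length $4$. Hence $-1$ is also an eigenvalue, a contradiction.
\end{proof}

\end{document}
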